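# Arnold diffusion without convexity in analytic nearly-integrable Hamiltonian systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Hamiltonians $h(I)+\varepsilon f(\theta,I)$ with $n\ge3$ degrees of freedom, where $h$ is isoenergetically nondegenerate and its Hessian may have any signature. We prove that, for a generic real-analytic $f$ and for every sufficiently small $\varepsilon$, there are orbits along which the actions drift by an amount independent of $\varepsilon$. The same method shows that, in three degrees of freedom, every analytic Hamiltonian with an elliptic equilibrium and an indefinite quadratic part can be approximated, on a fixed complex domain, by Hamiltonians for which the equilibrium is Lyapunov unstable. The splitting of separatrices is exponentially small in these problems, but we never estimate it. We attach a splitting potential to every invariant torus of a resonant cylinder, show that a torus can stop the drift only if a strong degeneracy occurs, and exclude this degeneracy by a maximum principle.

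*Keywords*: Arnold diffusion, splitting of separatrices, whiskered tori, non-convex Hamiltonians, elliptic equilibria.

*AMS subject classification*: 37J40, 37J25, 70H08.

## 1. Introduction and setup

### 1.1 Background and state of the art

Arnold [Arn64] conjectured that typical nearly-integrable Hamiltonian systems with three or more degrees of freedom have orbits whose actions change by a quantity of order one. In his mechanism, such orbits follow a chain of whiskered tori whose whiskers split.

For analytic systems the splitting is exponentially small, and its size depends on the arithmetic of the frequencies. Delshams, Gonchenko and Gutiérrez [DGG19] determined it for a torus with three cubic frequencies, in a model assumed to be isoenergetically nondegenerate but not convex. They point out that the mere existence of splitting could lead to diffusion by topological methods. The obstacle is that a chain involves *all* the tori of a resonant cylinder. These include tori that are only Lipschitz and have Liouville frequencies, for which no asymptotic formula is available.

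When the hyperbolicity is present in the unperturbed system, generic diffusion is well understood [CY04, Tre04, DLS06], also in the analytic category [CL22, GT17]. For a perturbation of a function $h(I)$ of the actions alone, generic diffusion was announced by Mather [Mat04] and established in [BKZ16, KZ20, CX23]; see [Mar24, GM22] for a geometric approach. These last results concern finitely differentiable perturbations, and they assume that $h$ is *convex*. Convexity provides hyperbolic tori at resonances, homoclinic orbits as minimizers of the action, and the variational construction of connecting orbits.

Convexity is also absent from a second conjecture of Arnold (see [FK18]): for $n\ge3$, a generic analytic elliptic equilibrium with indefinite quadratic part should be Lyapunov unstable. Resonant elliptic points of smooth 4-dimensional maps were studied in [KMV04] under a convexity assumption. Analytic unstable examples with nonresonant frequencies were built by Fayad [Fay23]. Recently, Fayad, Paradela, Saprykina and Seara [FPSS26] proved that instability is dense among locally integrable analytic Hamiltonians. Combined with an announced result of Krikorian, this would give density for $n\ge5$.

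In this paper we prove generic analytic diffusion with no convexity assumption, and density of unstable elliptic equilibria for $n=3$. We use several earlier ideas:

- the splitting potential comes from [Eli94, DG00], and the construction of the cylinder follows [BKZ16, CX23];
- the use of Birkhoff's theorem comes from [Moe02, GM22], and that of recurrence from [GT17, GLS20];
- the count of parameters against a family of barrier functions is due to [CY04];
- our comparison of invariant tori of two nearby systems adapts an argument of Gelfreich and Turaev [GT17], who assume a transverse homoclinic cylinder. Here no transversality is available.

### 1.2 Setup

We consider
$$H(\theta,I)=h(I)+\varepsilon f(\theta,I),\qquad \theta\in\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n,\quad I\in B, \tag{1}$$
where $B\subset\mathbb R^n$ is an open ball and $h$ is real-analytic. Write $\omega=\nabla h$. A point $I$ is *nondegenerate* if the isoenergetic condition
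$$\det\begin{pmatrix}h''(I)&\omega(I)\\ \omega(I)^\top&0\end{pmatrix}\ne0 \tag{2}$$
holds. This means that $\omega(I)\ne0$ and that the form $h''(I)$ is nondegenerate on $\omega(I)^\perp$. It may have any signature.

Fix $\rho>0$ and a closed complex ball $B_{\mathbb C}\supset B$ with the same center. Let $\mathcal B$ be the Banach space of functions that are continuous on $\{|\mathrm{Im}\,\theta|\le\rho\}\times B_{\mathbb C}$, holomorphic inside and real for real arguments, with the supremum norm. It is separable, and trigonometric polynomials in $\theta$ are dense in it.

For the second result, let $\mathcal E$ be the analogous space of functions on the closed unit ball of $\mathbb C^6$, restricted to those of the form
$$H=\sum_{j=1}^3\frac{\omega_j}2(\xi_j^2+\eta_j^2)+O_3(\xi,\eta). \tag{3}$$
The vector $\omega\in\mathbb R^3$ is not fixed.

### 1.3 Main results

**Theorem 1** (diffusion). *Let $n\ge3$ and $E\in\mathbb R$. There is a residual set $\mathcal G\subset\mathcal B$ with the following property. For any $f\in\mathcal G$, and any open set $\mathcal U\subset B$ containing a nondegenerate point of $h^{-1}(E)$, there exist $\ell,\varepsilon_0>0$ such that, for every $0<\varepsilon<\varepsilon_0$, the Hamiltonian (1) has an orbit of energy $E$ with*
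$$I(t)\in\mathcal U\quad(0\le t\le T),\qquad |I(T)-I(0)|\ge\ell .$$

**Theorem 2** (elliptic equilibria). *Let $H\in\mathcal E$ have frequencies $\omega_j$ of both signs. Then every neighborhood of $H$ in $\mathcal E$ contains a Hamiltonian for which the origin is Lyapunov unstable.*

**Remarks.**

1. No value of $\varepsilon$ is excluded in Theorem 1, and no arithmetic condition is imposed on the tori.
2. As in [BKZ16], the length $\ell$ depends on $f$. We do not cross strong double resonances, so we do not connect arbitrary regions of the energy level. We give no estimate of $T$.
3. Theorem 2 gives density, not genericity. The equilibria that we obtain have one resonance, of high order.

***Organization of the paper.*** In Section 2 we introduce a resonant model with three degrees of freedom and its splitting potentials. In Section 3 we determine what can stop the drift in this model, and in Section 4 we show that these obstructions are generically absent. Section 5 reduces both theorems to the model.

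## 2. The resonant model and its splitting potentials

### 2.1 The model

In canonical coordinates $(\varphi,q,J,p)\in\mathbb T^2\times\mathbb T\times\mathbb R^2\times\mathbb R$, we study the level $\mathsf H=0$ of
$$\mathsf H=\mathsf h(J,p)+\cos q+R(\varphi,q,J,p). \tag{4}$$
We assume that $\partial_p\mathsf h=0$ on a surface $p=p_*(J)$, and put
$$K_0(J)=\mathsf h(J,p_*(J))+1,\qquad e=\mathsf h+\cos q-K_0(J).$$
Thus $e$ is the energy of the pendulum. We assume that $K_0=0$ along a curve $J_2=\gamma(J_1)$, $J_1\in\mathcal I$, where $\mathcal I$ is a compact interval of length at least $40$.

Given $C_0\ge1$ and $\delta>0$, we call (4) a *model* if the following holds for $J_1\in\mathcal I$, $|J_2-\gamma|\le2$ and $|p-p_*|\le3\sqrt{C_0}$.

- **(M1)** The derivatives of $\mathsf h$ of orders $2$ to $100$ are bounded by $C_0$, and $\partial_p^2\mathsf h\ge1/C_0$.
- **(M2)** For some $\nu\ge1/\delta$, we have $\nu\le\partial_{J_2}\mathsf h\le2\nu$, $\ |\partial_{J_1}\mathsf h|\le C_0\nu$ and $|\gamma''|\ge1/(C_0\nu)$.
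- **(M3)** $\|R\|_{C^{50}}\le\delta$, and $R$ is supported in the interior of $\mathcal D=\{J_1\in\mathcal I,\ |J_2-\gamma|\le2,\ e\le2\}$.

No sign is prescribed for $\gamma''$. We always take $\delta$ small in terms of $C_0$. We write $o(1)$ for quantities that tend to $0$ with $\delta$, uniformly in $\nu$ and in the length of $\mathcal I$.

The *core* is the set
$$\mathcal C=\{\operatorname{dist}(J_1,\partial\mathcal I)>2,\ |J_2-\gamma|<1,\ e<1\}.$$
In the applications the model will coincide there with the true system. The *inner part* is defined by $\operatorname{dist}(J_1,\partial\mathcal I)\ge4$.

We use the standard theory of normal hyperbolicity [HPS77] in the following form (see [Eld13] for uniformity).

**(NH)** *Let a diffeomorphism have a compact invariant manifold whose normal rates dominate the $k$-th powers of its tangential rates. Under $C^k$-small perturbations that vanish near its invariant boundary, the manifold persists, together with its stable and unstable manifolds and their strong foliations. It contains every orbit that stays near it. These objects depend in a $C^1$ way on the perturbation, with a loss of at most five derivatives. The admissible size of the perturbation, and the resulting estimates, depend only on the rates and on bounds for the derivatives of the map.*

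We apply (NH) to time-one maps. The vector field of (4) is large, but its derivatives of order at least one are bounded independently of $\nu$. Hence the estimates are uniform. We use only a few constructions that lose derivatives, and the regularity in (M1) and (M3) is more than enough for them.

### 2.2 The cylinder and its whiskers

For $R=0$, the manifold $\{q=0,\ p=p_*(J)\}$ is normally hyperbolic, with linear tangential growth. By (NH) it persists as a symplectic graph $\widehat\Lambda$ over $(\varphi,J)$. We put
$$\Lambda=\widehat\Lambda\cap\{\mathsf H=0\}\cong\mathbb T^2\times\mathcal I .$$
The flow on $\Lambda$ preserves a smooth volume, is integrable near the boundary, and has $\dot\varphi_2>0$. We denote by $\Pi$ its return map to the annulus $\{\varphi_2=0\}$.

Let $W^u$ be the local unstable manifold of $\widehat\Lambda$, continued along the upper separatrix over $q<\pi+1$. Let $W^s$ be the local stable manifold, continued along the same separatrix over $q>\pi-1$. They cut the section $q=\pi$ along graphs $p=P^{u,s}(\varphi,J)$. The functions
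$$K^{u,s}(\varphi,J)=\mathsf H(\varphi,\pi,J,P^{u,s}(\varphi,J))$$
equal $K_0+o(1)$ in $C^{20}$. By (M2), their zero levels are hypersurfaces of $\mathbb T^2\times\mathbb R^2$ of the form
$$\Sigma^{u,s}=\{J_2=G^{u,s}(\varphi,J_1)\},\qquad G^{u,s}=\gamma(J_1)+o(1)/\nu\quad\text{in }C^{20}. \tag{5}$$
We use $(\varphi,J_1)$ as coordinates on both, and define the *splitting function*
$$\Delta=G^u-G^s .$$
Since $\partial_p\mathsf H>0$ near the separatrix at $q=\pi$, the zeros of $\Delta$ are homoclinic points. At a point of zero energy on this part of the section, $p-P^s$ and $J_2-G^s$ have opposite signs.

The *orbits* on $\Sigma^{u,s}$ are the characteristics, parameterized by $\varphi_2$:
$$\frac{d\varphi_1}{d\varphi_2}=-\partial_{J_1}G^{u,s},\qquad \frac{dJ_1}{d\varphi_2}=\partial_{\varphi_1}G^{u,s}. \tag{6}$$
By (5) and (M2), the return maps of (6) to any section $\varphi_2=\text{const}$ are area-preserving monotone twist maps.

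A vector tangent to a strong leaf of $W^u$ is symplectically orthogonal to $W^u$. Indeed, the symplectic product is invariant and tends to $0$ in backward time. Hence the projection along the leaves, from $\widehat\Lambda$ to $W^u\cap\{q=\pi\}$, is exact symplectic for the form $J\cdot d\varphi$, and it carries $\mathsf H$ to $K^u$. It therefore maps orbits of $\Lambda$ to orbits of $\Sigma^u$.

We compose this projection with a slide along the orbit that restores the value of $\varphi_2$, and call the result $j^u:\Lambda\to\Sigma^u$. The map $j^s:\Lambda\to\Sigma^s$ is defined in the same way. Both change $J_1$ by $o(1)$. The map
$$\sigma=j^s\circ(j^u)^{-1}:\Sigma^u\to\Sigma^s$$
conjugates the two flows (6) and is homotopic to the identity. The form $\sigma^*(J\cdot d\varphi)-J\cdot d\varphi$ is exact.

### 2.3 Invariant tori and splitting potentials

We use Birkhoff's theorem as stated in [Mat84].

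*Let an area-preserving monotone twist map of the cylinder leave invariant an open annulus that contains a neighborhood of one end and avoids a neighborhood of the other. Then the frontier of this annulus is a Lipschitz graph.*

The Lipschitz constant is controlled by the twist and by the $C^1$ norm of the map.

An *invariant torus* $\mathcal T\subset\Lambda$ is the union of the orbits through a $\Pi$-invariant essential simple closed curve.

**Lemma 3.** *The tori $\mathcal T^{u,s}=j^{u,s}(\mathcal T)$ are graphs*
$$J=c+\nabla S^{u,s}(\varphi),\qquad S^{u,s}\in C^{1,1}(\mathbb T^2),$$
*with the same $c\in\mathbb R^2$. The oscillation of $J_1$ on $\mathcal T$ is $o(1)$.*

***Proof.*** By Birkhoff's theorem, $\mathcal T^{u,s}$ are Lipschitz graphs over $\varphi$. They are unions of characteristics, so $J\cdot d\varphi$ is closed on them. Their cohomology classes agree because $\sigma$ is exact.

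Let $\delta'>0$ bound the term $o(1)$ in (5). Take two points of $\mathcal T^u$ with the same $\varphi_2$, whose values of $J_1$ differ by $d$, and follow them for a time $\nu/\sqrt{\delta'}$. By (6), each $J_1$ changes by $O(\sqrt{\delta'})$. The difference of the two angles $\varphi_1$ then changes by at least $(d/C-C\sqrt{\delta'})/\sqrt{\delta'}$. Orbits on a graph preserve their order, so this change is less than $2\pi$. Hence $d=O(\sqrt{\delta'})$. ∎

We define the *splitting potential* of $\mathcal T$ as
$$\mathcal L=S^u-S^s\in C^{1,1}(\mathbb T^2),$$
and denote by $\operatorname{Min}\mathcal L$ the set of its minimum points. We identify $\mathcal T^u$ with $\mathbb T^2$ through $\varphi$. Let $\Delta_{\mathcal T}$ be the restriction of $\Delta$ to $\mathcal T^u$. The mean value theorem, applied to $G^s$ in the variable $J_1$, gives
$$\Delta_{\mathcal T}=\partial_2\mathcal L-\vartheta(\varphi)\,\partial_1\mathcal L \tag{7}$$
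with $\vartheta$ continuous. The number $\partial_1\mathcal L(\varphi)$ is the height, in the coordinate $J_1$, of $\mathcal T^u$ above $\mathcal T^s$.

## 3. The obstructions to diffusion

**Proposition 4.** *Let $a<b$, with $[a-1,b+1]$ in the inner part. Assume that no orbit segment of zero energy goes from $J_1\le a$ to $J_1\ge b$ inside the core. Then there is an invariant torus $\mathcal T\subset\{a-1\le J_1\le b+1\}$ with one of the following properties.*

- **(O1)** *$\Delta$ vanishes along an orbit segment of $\mathcal T^u$.*
- **(O2)** *The rotation number of $\mathcal T$ is rational.*
- **(O3)** *There are an integer $N$ and disjoint closed sets $Q_0,\dots,Q_4\subset\mathbb T^2$, each a finite union of rational rectangles, such that every orbit segment of length $N$ on $\mathcal T^u$ meets $Q_i\cap\operatorname{Min}\mathcal L$ for every $i$.*

*The same holds for orbits going from $b$ to $a$.*

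***Proof.*** The last assertion follows from the first by changing the signs of $\varphi_1$ and $J_1$. We prove the first in four steps.

*Step 1: the reachable set.* Let $\mathcal N=\{\mathsf H=0,\ |J_2-\gamma|<1,\ e<1\}$. Let $U$ be the open set of endpoints of orbit segments in $\mathcal N$ that start in $\{J_1<a\}$. By hypothesis, $U\subset\{J_1<b\}$. Define
$$Y=\{x\in\Lambda:\ \text{the strong leaf of }x\text{ in }W^s\text{ meets }U\}.$$
The set $Y$ is open and forward invariant, and it contains $\Lambda\cap\{J_1<a\}$. By preservation of volume, $\overline Y$ is invariant, and points recurrent for the time-one map are dense in it. Such a point of $Y$ belongs to $\overline U$, so $\overline Y\subset\{J_1\le b\}$.

We claim the following.

> (∗) If $\Delta$ has opposite signs at the ends of an orbit segment in $j^u(\overline Y)$, then this segment contains a zero of $\Delta$ that belongs to $j^s(\overline Y)$.

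By approximation, we may assume that the segment lies on the orbit of $j^u(x)$, with $x\in Y$ recurrent. We may also place $x$ far enough back on its orbit.

The set $U$ contains a small arc transverse to $W^s$ at a point of the leaf of $x$. The inclination lemma [Sab13] says that the images of such an arc contain subarcs that approach uniformly the local unstable leaves along the forward orbit of $x$. By recurrence, $U$ contains arcs converging to the unstable leaf of $x$.

Let these arcs flow to the section $q=\pi$. We obtain arcs in $U$ converging to the given segment. The function $p-P^s$ changes sign on them, so they meet $W^s$. Each intersection point lies on the leaf of a point of $Y$. Passing to the limit proves (∗).

*Step 2: the frontier torus.* In the annulus $\{\varphi_2=0\}$, let $X$ be the connected component of $\overline Y$ that contains the lower boundary. Let $V$ be the component of the complement of $X$ that contains the upper boundary. Then $V$ is an invariant annulus.

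By Birkhoff's theorem, applied in $\Sigma^s$, the frontier of $V$ is an invariant curve and $V$ is the region above it. This curve generates an invariant torus $\mathcal T\subset\overline Y$. By Lemma 3, $\mathcal T\subset\{a-1\le J_1\le b+1\}$. The definition of $X$ gives:

> (∗∗) A continuum in $\overline Y\cap\{\varphi_2=0\}$ that meets $\mathcal T$ has no point above $\mathcal T$.

From now on we assume that (O1) and (O2) fail for $\mathcal T$, and we prove (O3).

*Step 3: $\nabla\mathcal L$ has degree zero on every disc.* Let
$$Z^\pm=\overline{\{\pm\Delta_{\mathcal T}>0\}},\qquad Z=Z^+\cap Z^-.$$
Since (O1) fails, $Z^+\cup Z^-=\mathbb T^2$.

We first show that the points of $\mathcal T^u$ over $Z$ belong to $j^s(\overline Y)$. Take a small flow box around such a point. Suppose that no orbit segment of the box carried both signs of $\Delta$. Then the segments with $\Delta\ge0$ and those with $\Delta\le0$ would form two nonempty closed families covering the box. They would be disjoint because (O1) fails, and this contradicts connectedness. So (∗) applies in arbitrarily small boxes, which proves the assertion.

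Now suppose that $\nabla\mathcal L$ has no zero on the boundary of a closed disc $D\subset\mathbb R^2$, and has nonzero degree there. By (7), the map $(\partial_1\mathcal L,\Delta_{\mathcal T})$ has the same degree. In particular, both sets $Z^\pm$ are nonempty. The function
$$\widetilde\Delta=\operatorname{dist}(\cdot,Z^-)-\operatorname{dist}(\cdot,Z^+)$$
vanishes exactly on $Z$, and has the sign of $\Delta_{\mathcal T}$ wherever the latter is nonzero. Hence $(\partial_1\mathcal L,\widetilde\Delta)$ also has nonzero degree on $D$.

For small $\tau_0>0$ and $0\le\tau\le\tau_0$, the system
$$\partial_1\mathcal L=\tau,\qquad\widetilde\Delta=0$$
has no solution on $\partial D$. The Leray–Schauder continuation theorem gives a continuum of solutions $(\varphi,\tau)$ that meets both $\tau=0$ and $\tau=\tau_0$.

The corresponding points of $\mathcal T^u$ form a continuum in $j^s(\overline Y)$. It meets $\mathcal T^s$ and has a point above $\mathcal T^s$. Projecting it along the flow to $\varphi_2=0$, we contradict (∗∗).

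*Step 4: the minima cross every orbit.* Sard's theorem holds for $C^{1,1}$ functions on a surface [Bat93]. Take regular values $\tau$ decreasing to $\min\mathcal L$.

If a component of $\{\mathcal L\le\tau\}$ contained no noncontractible loop, it would lift to the plane. Its outer boundary would then enclose a disc on which $\nabla\mathcal L$ has degree one, contrary to Step 3. So these sublevel sets contain noncontractible loops. Taking Hausdorff limits of arcs of their lifts, we find continua of arbitrarily large diameter in the lift $\widetilde M\subset\mathbb R^2$ of $\operatorname{Min}\mathcal L$. By (7) and the failure of (O1), $\widetilde M$ contains no orbit segment.

The return map on $\mathcal T^u\cap\{\varphi_2=0\}$ has irrational rotation number. It therefore has a unique minimal set $\mathcal K$, which is perfect and is the limit set of every orbit. Project the above continua along the lifted orbits to the line $\varphi_2=0$. We claim that one of the resulting intervals has a point of the lift of $\mathcal K$ in its interior.

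Suppose not. No continuum lies in a single orbit, so each lies in the closed strip swept out by a gap of $\mathcal K$. Gaps are wandering, so such a strip has area at most $4\pi^2$. Its boundaries are uniformly Lipschitz graphs over $\varphi_2$. A long continuum must therefore cross a piece of the strip of unit length and very small width. After translation and passage to the limit, $\widetilde M$ contains an orbit segment, which is a contradiction.

Let $C$ be a continuum given by the claim. In the interior of its projection choose five points of the lift of $\mathcal K$, lying on distinct orbits of the torus. Take small closed intervals around them, and let $C_0,\dots,C_4$ be the parts of $C$ that project onto these intervals.

Since $C$ is compact, the images of the $C_i$ in $\mathbb T^2$ are disjoint if the intervals are small enough. Enclose them in disjoint sets $Q_i$ as in (O3). Every orbit enters each of the five intervals within a bounded time, and so meets each $C_i$ within a bounded time. This is (O3). ∎

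## 4. Generic absence of obstructions

### 4.1 Rich families

Consider models with a fixed $\mathsf h$ and with $R=R(\varepsilon,f)$. Here $\varepsilon$ ranges over an interval and $f$ over an open subset of a separable Banach space. We call the family *rich* if:

- the map $(\varepsilon,f)\mapsto R\in C^{50}$ is of class $C^1$;
- at every $(\varepsilon,f)$, the $C^{50}$-closure of the range of $\partial_fR$ contains all smooth functions supported in the core.

Put $T_g(\varphi,J)=(\varphi,J+\nabla g(\varphi))$.

**Lemma 5.** *In a rich family, each of the following first-order variations can be approximated in $C^3$ by varying $f$.*

*(a) $\Pi$ is composed with the Hamiltonian flow of a given smooth function supported in the core.*

*(b) Over the inner part, $j^u$ is replaced by $T_{\mu g}\circ j^u$, for a given $g\in C^\infty(\mathbb T^2)$, while $\Pi$ and $j^s$ do not change.*

***Proof.*** By richness and (NH), it suffices to realize these variations by perturbations $\mathsf H+\mu F$ with $F$ supported in the core.

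For (a), take a flow box of $\widehat\Lambda$ next to the section. Define $F$ there as the given function times a bump function of the time, with integral one. Extend $F$ so that $dF$ vanishes on the symplectic complement of $T\widehat\Lambda$. Then $\widehat\Lambda$ remains invariant, and $\Pi$ varies as required.

For (b), use a flow box along the upper separatrix, with $\pi/2<q<\pi-1$. Let $F$ be the value of $-g$ at the point where the orbit reaches $q=\pi$, times a bump function of the time with integral one, suitably cut off. This perturbation does not affect $\widehat\Lambda$ or $W^s$. To first order, it composes the passage to $q=\pi$ with $T_{\mu g}$. ∎

We will repeatedly use a count of dimensions.

**Lemma 6.** *Let $\Phi(\xi,f)\in\mathbb R^m$ be of class $C^1$, where $\xi\in\mathbb R^d$ and $d<m$. If $\partial_f\Phi$ is onto at every zero of $\Phi$, then the set of $f$ for which $\Phi(\cdot,f)$ has a zero is meagre.*

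***Proof.*** Near a zero, choose $m$ directions $f_i$ on which $\partial_f\Phi$ is invertible. For fixed $f$, the equation $\Phi(\xi,f+\sum\mu_if_i)=0$ defines $\mu$ as a $C^1$ function of $\xi$, whose image has measure zero. Hence a small closed piece of the zero set projects onto a closed set of $f$ with empty interior. Countably many such pieces cover the zero set. ∎

### 4.2 Removal of the three obstructions

**Proposition 7.** *In a rich family, the following holds for a residual set of $f$ and for every $\varepsilon$. No invariant torus of the inner part satisfies (O1) or (O3), and no two disjoint ones satisfy (O2). If the family does not depend on $\varepsilon$, none satisfies (O2).*

***Proof.*** *Obstruction (O1).* Fix a small rational $\tau>0$. For $x\in\Lambda$, let $x_i$ be the point of its orbit after $\varphi_2$-time $i\tau$, for $i=0,\dots,4$. Let $\Phi_i$ be the value of $J_2-G^s(\varphi,J_1)$ at $j^u(x_i)$. If (O1) holds, then $\Phi=0$ for some $x$ and $\tau$.

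Under the variation (b), $\Phi_i$ changes by $\partial_2g-\partial_{J_1}G^s\,\partial_1g$. These five expressions are evaluated at distinct points of $\mathbb T^2$, so they can be prescribed independently. There are five equations and four unknowns $(x,\varepsilon)$, and Lemma 6 applies.

*Obstruction (O2).* On an invariant Lipschitz graph with rational rotation number, all periodic points have the same minimal period $m$. At such a point, $M=D\Pi^m$ preserves the cone of one-sided tangent directions to the graph. So $M$ has a positive eigenvalue, and $\operatorname{tr}M\ge2$.

Therefore the graph contains either a periodic point with $\operatorname{tr}M=2$, or an arc common to the unstable and stable manifolds of hyperbolic periodic points.

In the second case, choose two points of the arc on distinct orbits. We take them from countable families of points of the unstable manifold that depend in a $C^1$ way on the parameters. Both lie on a given compact arc of the stable manifold. These are two equations in the single unknown $\varepsilon$. They can be varied independently by (a), using functions supported near the two points. By Lemma 6, this case does not occur for generic $f$.

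In the first case, we have the three equations $\Pi^m(x)=x$ and $\operatorname{tr}M=2$. By (a), we can move $\Pi^m(x)$ arbitrarily, and vary $M$ by $AM$ with $A$ any traceless matrix. So the equations are independent unless $M=\mathrm{Id}$. If $M=\mathrm{Id}$, we replace the trace equation by the vanishing of the two off-diagonal entries.

Two distinct orbits of this kind give at least six independent equations in the five unknowns $(x,x',\varepsilon)$. If there is no parameter $\varepsilon$, a single orbit gives at least three equations in two unknowns. Lemma 6 applies in both situations.

*Obstruction (O3).* There are countably many choices of $N,Q_0,\dots,Q_4$, and we fix one. Let $\mathcal Z$ be the set of $(\varepsilon,f)$ for which some torus of the inner part satisfies (O3) with these data. This set is closed, because the tori are locally uniformly Lipschitz. It suffices to show that each $(\varepsilon_*,f_*)$ has a closed neighborhood whose intersection with $\mathcal Z$ projects onto a set of $f$ with empty interior.

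For $\mu\in\mathbb R^4$, choose $g_\mu\in C^\infty(\mathbb T^2)$, linear in $\mu$, with
$$g_\mu=\mu_i\ \text{ on }Q_i\quad(i=0,\dots,4),\qquad\text{where }\mu_0:=0 .$$
Let $\eta>0$ be small. Below, $C$ denotes constants independent of $\eta$.

Choose directions $f_1,\dots,f_4$ approximating the variations (b) associated with $g_\mu$. For the system with parameters $(\varepsilon,f+\sum\mu_if_i)$, put
$$\widetilde\Sigma=T_{g_\mu}^{-1}(\Sigma^u),\qquad\widetilde\sigma=\sigma\circ T_{g_\mu}.$$
Let $\Theta$ be a primitive of $\widetilde\sigma^*(J\cdot d\varphi)-J\cdot d\varphi$, normalized at a fixed point of the coordinates. By Lemma 5, we can choose the $f_i$ and a neighborhood of $(\varepsilon_*,f_*)$ so that, in $C^2$:

- the $\mu$-derivatives of $\widetilde\Sigma$, $\Sigma^s$, $\widetilde\sigma$ and $\Theta$ are bounded by $\eta$;
- their $\varepsilon$-derivatives are bounded by $C$.

Suppose that the projection has an interior point $f$. Then every $\mu$ in a small cube comes with a value $\varepsilon(\mu)$ and a torus satisfying (O3), of class $c(\mu)$.

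The map $\mu\mapsto(\varepsilon,c)$ is bounded and takes values in $\mathbb R^3$. In a grid of $k^4$ points of the cube, two points have images at distance $O(k^{-4/3})$, while their own distance is at least a constant times $1/k$. For $k$ large we obtain $\mu\ne\mu'$ such that
$$|\varepsilon-\varepsilon'|+|c-c'|\le\eta d,\qquad d:=|\mu-\mu'|. \tag{8}$$
Primes will refer to the second system. The two sets of data $(\widetilde\Sigma,\Sigma^s,\widetilde\sigma,\Theta)$ differ by at most $C\eta d$.

Put $\widetilde S=S^u-g_\mu$. The graph $\widetilde{\mathcal T}$ of $c+\nabla\widetilde S$ is invariant in $\widetilde\Sigma$, and $\widetilde\sigma(\widetilde{\mathcal T})=\mathcal T^s$. The orbits of $\widetilde{\mathcal T}$ and of $\mathcal T^u$ have the same projections to $\mathbb T^2$. For a suitable choice of the additive constant in $S^s$,
$$S^s(\bar\varphi)=\widetilde S(\varphi)+\Theta(z)-c\cdot(\bar\varphi-\varphi) \tag{9}$$
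whenever $z\in\widetilde{\mathcal T}$ lies over $\varphi$ and $\widetilde\sigma(z)$ lies over $\bar\varphi$. We normalize the second system in the same way, and define
$$w^u=\widetilde S'-\widetilde S,\qquad w^s=S^{s\,\prime}-S^s .$$
Then
$$\mathcal L'-\mathcal L=w^u-w^s+g_{\mu'-\mu}. \tag{10}$$

The two tori need not be $O(d)$-close. However, by (8), they are $\eta d$-close over any critical point of $w^u$ or $w^s$. We use this fact twice.

First, take a minimum point of $w^s$. Apply $\widetilde\sigma^{-1}$ and $\widetilde\sigma'^{-1}$ to the two points lying over it. The images are $C\eta d$-close. Subtracting the two identities (9) gives
$$\min w^s\ge\min w^u-C\eta d. \tag{11}$$

Second, take a minimum point of $w^u$. The orbits of $\widetilde{\mathcal T}$ and $\widetilde{\mathcal T}'$ starting over it stay $C\eta d$-close for a time $N$. The increments of $\widetilde S$ and $\widetilde S'$ along them are the integrals of $(J-c)\cdot d\varphi$ and $(J-c')\cdot d\varphi$. These differ by at most $C\eta d$. Since $\widetilde S'$ is Lipschitz, we get
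$$w^u\le\min w^u+C\eta d \tag{12}$$
along an orbit segment of length $N$ of the first system.

By (O3), this segment contains a point $\varphi\in Q_i\cap\operatorname{Min}\mathcal L$, for any given $i$. Evaluating (10) at this point, and using (11) and (12), we obtain
$$\min\mathcal L'\le\mathcal L'(\varphi)\le\min\mathcal L+(\mu_i'-\mu_i)+C\eta d .$$
Exchanging the two systems gives, for any $j$,
$$\min\mathcal L\le\min\mathcal L'+(\mu_j-\mu_j')+C\eta d .$$
Add these two inequalities, taking one of the indices equal to $0$. We find $|\mu_i'-\mu_i|\le C\eta d$ for all $i$. Thus $d\le C\eta d$, which is impossible for small $\eta$. ∎

## 5. Proof of the main results

### 5.1 Normal form near a resonance

Fix an open set $\mathcal U$ as in Theorem 1, and a trigonometric polynomial $f_0\in\mathcal B$. We construct a ball of perturbations, arbitrarily close to $f_0$, that leads to rich families of models.

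*Choice of the resonance.* By (2), the map $I\mapsto\omega/|\omega|$ is a local diffeomorphism from $h^{-1}(E)$ to the sphere. So $\mathcal U$ contains a nondegenerate point of $h^{-1}(E)$ near which no nonzero harmonic of $f_0$ is resonant.

At this point choose subspaces $F'\subset F\subset\omega^\perp$, of dimensions $n-3$ and $n-2$, on both of which $h''$ is nondegenerate. Approximate them by rational subspaces. Then move the point slightly along $h^{-1}(E)$, to a point $I^\circ$ with $\omega(I^\circ)\perp F$.

After a linear symplectic change given by a matrix in $GL(n,\mathbb Z)$, we have $\theta=(\varphi,q,x)$ and $I=(J,p,y)$, with $x$ and $y$ of dimension $n-3$. At $I^\circ$:

- $\partial_ph=0$ and $\partial_yh=0$;
- $A=\partial_y^2h$ is nondegenerate;
- the Hessian of $h$ in $(p,y)$ is nondegenerate.

For $n=3$ the variables $x,y$ are absent.

*Averaging.* Let $\bar f_0(I)$ be the mean of $f_0$. On a fixed neighborhood of $I^\circ$, one averaging step, $O(\varepsilon)$-close to the identity, transforms $h+\varepsilon f_0$ into $h_\varepsilon+O(\varepsilon^2)$ in $C^{100}$, where $h_\varepsilon=h+\varepsilon\bar f_0$.

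Let $y_\varepsilon(J,p)$ solve $\partial_yh_\varepsilon=0$. For $|x|<1$, make the canonical change
$$y\mapsto y-y_\varepsilon,\qquad\varphi\mapsto\varphi+\partial_Jy_\varepsilon\cdot x,\qquad q\mapsto q+\partial_py_\varepsilon\cdot x .$$
It gives
$$h_\varepsilon=\widetilde h_\varepsilon(J,p)+\tfrac12\langle A_\varepsilon(J,p,y)y,y\rangle,$$
with $A_\varepsilon$ close to $A$ near $I^\circ$.

Since $h''$ is nondegenerate on $F'$ and on $F$, we have $\partial_p^2\widetilde h_\varepsilon\ne0$. Since it is nondegenerate on $F$ and on $\omega^\perp$, the critical value of $\widetilde h_\varepsilon$ with respect to $p$ has level curves of nonzero curvature in the $J$-plane.

Replacing $H$ by $-H$ if necessary, which only reverses time, we may assume $\partial_p^2\widetilde h_\varepsilon>0$. Permuting or changing the signs of the $\varphi_i$, we may also assume $\partial_{J_2}\widetilde h_\varepsilon>0$.

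*Choice of the perturbation.* In the new coordinates for $\varepsilon=0$, consider
$$W=\cos q-\tfrac12L^2\langle A^{-1}x,x\rangle,$$
where $L$ is a large constant. Given $\delta_1>0$, choose $W_1\in\mathcal B$ that is $\delta_1$-close to $W$ in $C^{100}$, for $|x|\le1$ and $I$ near $I^\circ$. Take $\alpha>0$ so small that $\alpha W_1$ is as small as we wish in $\mathcal B$. Our ball is
$$\mathcal O=\{f:\ \|f-f_0-\alpha W_1\|<\alpha\delta_1\}.$$

Put $\lambda=\sqrt{\alpha\varepsilon}$. Divide the actions, measured from $I^\circ$, by $\lambda$, and divide $H-E$ by $\lambda^2$. For $f\in\mathcal O$ and $\varepsilon$ small, the Hamiltonian becomes
$$\mathsf h(J,p)+\cos q+\tfrac12\langle Ay,y\rangle-\tfrac12L^2\langle A^{-1}x,x\rangle+R_1,\qquad\|R_1\|_{C^{100}}\le C\delta_1. \tag{13}$$
This holds for $|x|,|y|\le1$ and over a sufficiently small fixed neighborhood of $I^\circ$. The term containing $A_\varepsilon-A$ has been included in $R_1$.

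The function $\mathsf h$ satisfies (M1) and (M2), with $\nu$ of order $1/\lambda$. The constant $C_0$ does not depend on $L$, $\delta_1$, $\alpha$ or $\varepsilon$. The interval $\mathcal I$ has length $\ell_0/\lambda$, with $\ell_0>0$ independent of $\varepsilon$ and of $f\in\mathcal O$.

We multiply $R_1$ by a cutoff function of $(q,J,p)$ that is supported in the interior of $\mathcal D$ and equals $1$ on a fixed neighborhood of $\overline{\mathcal C}$.

### 5.2 Reduction to three degrees of freedom and proof of Theorem 1

For $R_1=0$, the manifold $\{x=y=0\}$ is invariant for (13), and the normal equation is $\ddot x=L^2x$, whatever the signature of $A$. The tangential rates are bounded in terms of $C_0$. Choose $L$ large and then $\delta_1$ small. By (NH), there is an invariant graph
$$\mathcal M=\{(x,y)=(X,Y)(\varphi,q,J,p)\}$$
over $\mathcal D$. The functions $X,Y$ vanish near $\partial\mathcal D$ and tend to $0$ in $C^{95}$ with $\delta_1$.

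We need canonical coordinates on $\mathcal M$. Some care is required, because $\nabla\mathsf h$ is large.

Let $\Omega_0$ be the standard form on $\mathcal D$. Put $\beta=Y\cdot dX$ and $\Omega_t=\Omega_0+t\,d\beta$, so that $\Omega_1$ is the form induced on $\mathcal M$. Define $v_t$ by $\iota_{v_t}\Omega_t=-\beta$. Its flow $\psi_t$ satisfies $\psi_t^*\Omega_t=\Omega_0$.

Let $H_{\mathcal M}$ be the restriction of (13) to $\mathcal M$, and let $\mathcal V$ be its vector field. Then
$$\pm\,dH_{\mathcal M}(v_t)=\Omega_1(\mathcal V,v_t)=\beta(\mathcal V)+(1-t)\,d\beta(\mathcal V,v_t).$$
The field $\mathcal V$ enters the right-hand side only through $\mathcal VX$ and $\mathcal VY$. By invariance, these are the values of $\dot x$ and $\dot y$ on $\mathcal M$. They are small, uniformly in $\nu$.

Hence $H_{\mathcal M}\circ\psi_1-H_{\mathcal M}$ is small in $C^{50}$, and so is $H_{\mathcal M}-\mathsf h-\cos q$. For $\delta_1$ and $\varepsilon$ small, $H_{\mathcal M}\circ\psi_1$ is therefore a model. Its orbits in the core are orbits of the original system.

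The range $0<\varepsilon<\varepsilon_0$ is covered by countably many short intervals. On each of them we keep the coordinates and $\mathsf h$ fixed, and put the dependence on $\varepsilon$ into $R_1$.

The resulting families are rich. Indeed, they are $C^1$ by (NH). Given a smooth $F$ supported in the core, extend $F\circ\psi_1^{-1}$ from $\mathcal M$ so that its differential vanishes on the symplectic complement of $T\mathcal M$. Adding $\mu$ times this extension changes neither $\mathcal M$ nor $\psi_1$, and it adds $\mu F$ to the model. Finally, the extension can be approximated in $C^{90}$, on the real domain, by elements of $\mathcal B$.

***Proof of Theorem 1.*** Proposition 7 gives a residual subset of $\mathcal O$ on which its conclusion holds for all $0<\varepsilon<\varepsilon_0$. Take $f$ in this subset, and any such $\varepsilon$.

In the inner part choose two intervals $[a,b]$ of length $\ell_0/(3\lambda)$, whose enlargements $[a-1,b+1]$ are disjoint. If neither were crossed by an orbit in the core, Proposition 4 would give two disjoint invariant tori, each satisfying one of (O1)–(O3). This contradicts Proposition 7.

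So one of the intervals is crossed. In the original variables, we obtain an orbit of energy $E$ whose actions stay in $\mathcal U$ and change by at least a fixed multiple of $\ell_0$.

Such balls $\mathcal O$ exist arbitrarily close to every trigonometric polynomial, so their union is open and dense. By separability, countably many of them have the same union. The conclusion therefore holds, for the given $\mathcal U$, on a residual subset of $\mathcal B$. We obtain $\mathcal G$ by intersecting these sets over a countable base of open sets $\mathcal U$. ∎

### 5.3 Proof of Theorem 2

*Preparation.* Put $I_j=(\xi_j^2+\eta_j^2)/2$. After a small perturbation, $\omega$ is nonresonant and the Birkhoff normal form of degree four is $\omega\cdot I+\frac12Q(I,I)$, with $Q$ nondegenerate on $\omega^\perp$.

Since the $\omega_j$ have both signs, there is $v\in\omega^\perp$ with positive components and $Q(v,v)\ne0$. The direction in $\omega^\perp$ that is $Q$-orthogonal to $v$ is not isotropic. Approximate it by a primitive vector $k\in\mathbb Z^3$ with $m:=|k|_1\ge5$.

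Now move $\omega$ slightly so that its resonances are exactly the multiples of $k$. Adjusting $v$, we still have
$$\omega\cdot v=0,\qquad Q(k,v)=0,\qquad Q(v,v)\ne0,\qquad Q(k,k)\ne0,\qquad v_j>0 .$$

After a small change in one coefficient of degree $m$, the resonant normal form of degree $m$ reads, in action-angle variables,
$$H=h(I)+\kappa\prod_jI_j^{|k_j|/2}\cos q+O\bigl(|I|^{(m+1)/2}\bigr),\qquad\kappa>0, \tag{14}$$
where $q=k\cdot\theta+\text{const}$.

We will add to $H$ a function $f$ in the unit ball of the space $\mathcal E_m$ of analytic functions, on the same complex ball, that vanish to order $m+1$ at the origin. This only affects the remainder of (14). On compact real sets away from the origin, $\mathcal E_m$ is $C^{100}$-dense.

*A chain of models.* Complete $q$ to canonical coordinates $(\varphi,q,J,p)$. We may assume $Q(k,k)>0$, by changing the sign of $H$ and shifting $q$ by $\pi$. This reverses time, which is harmless because Proposition 4 applies in both directions.

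The equations $h=\partial_ph=0$ define a curve $I(s)=sv+O(s^2)$. For small $s>0$ it lies in the region where all $I_j>0$. The two frequencies $\partial_{J_i}h(0)$ are nonzero. Choosing the signs of the $\varphi_i$, we may assume that $\partial_{J_2}h>0$ and that $J_1$ increases with $s$.

Let $\lambda(s)^2$ be the coefficient of $\cos q$ at $I(s)$. Then $\lambda$ is of order $s^{m/4}$, so $\lambda\ll s$. Center the actions at $I(s)$, divide them by $\lambda$, and divide $H$ by $\lambda^2$.

Over $\mathcal I=[-20,20]$ we obtain the form (4), with a remainder of size $O(\lambda/s+\sqrt s)$. Conditions (M1) and (M2) hold with a fixed $C_0$ and with $\nu$ of order $1/\lambda$, because $Q(k,k)$ and $Q(v,v)$ are nonzero. After a cutoff we thus have, for each $s\le s_0$, a rich family of models parameterized by $f$. The number $s_0$ does not depend on $f$.

Choose $s_0>s_1>\dots\to0$ so that consecutive centers are at distance $10$ in the scaled variable $J_1$. By Proposition 7 and Baire's theorem, there are arbitrarily small $f\in\mathcal E_m$ such that no torus in the inner part of any of these models satisfies (O1), (O2) or (O3). Fix such an $f$.

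*Gluing.* By (5) and (6), the return map of each model has the form
$$(\varphi_1,J_1)\mapsto\Bigl(\varphi_1+\text{const}+\frac{\chi(J_1)+o(1)}\nu,\ \ J_1+\frac{o(1)}\nu\Bigr),$$
with $|\chi'|$ bounded above and below. Moser's small twist theorem [Mos62, Ort96] gives invariant curves for such exact maps, with a smallness condition independent of $\nu$ and of the additive constant. So, for $s_0$ small, each cylinder has invariant tori near $J_1=-7$ and near $J_1=7$.

The piece of cylinder between these two tori is invariant for the true Hamiltonian. By (NH), each cylinder contains every orbit that stays near it. Hence consecutive pieces coincide on their overlap, and so do their whiskers.

Fix a large $i$. Paste together the pieces for $s_0,\dots,s_i$, keeping the cutoff only at the two extreme ends. We obtain a single normally hyperbolic cylinder with integrable ends and a twist return map. Its whiskers cut the common section $q=\pi$ along graphs as in (5).

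The proof of Proposition 4 uses only these properties and Lemma 3, so it applies to the pasted cylinder. By Lemma 3, any obstructing torus would lie in the inner part of one of the models. Properties (O1)–(O3) do not depend on the scaling, so no such torus exists.

Therefore true orbits of zero energy go from near $I(s_i)$ to near $I(s_0)$, and also in the opposite direction. Since $s_i\to0$ while $s_0$ is fixed, the origin is Lyapunov unstable for $H+f$. ∎
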